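# Drawstring limits with a uniform minA bound, and the failure of scalar compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kazaras and Xu showed that 3-tori with almost nonnegative scalar curvature and no small minimal surfaces can converge to a flat torus with one circle pulled to a point. We show that, on any closed manifold of dimension at least 3, every 1-Lipschitz length-space quotient with connected fibres arises in this way. The lower bound on minimal hypersurface areas is independent of the quotient. Consequently, every Riemannian torus is such a limit, and both the Gromov–Sormani minA compactness conjecture and the Marques–Neves minA sphere stability conjecture are false. In the other direction, we prove that scalar curvature lower bounds pass to smooth volume-preserving intrinsic flat limits in dimension 3.

## 1. Introduction

All manifolds are connected. We write $\operatorname{minA}(g)$ for the infimum of the areas of closed embedded minimal hypersurfaces. *VF convergence* means Sormani–Wenger intrinsic flat convergence [SW], together with convergence of the volumes to the mass of the limit.

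Sormani's survey [So1] contains three conjectures on closed oriented 3-manifolds with uniformly bounded volume and diameter.

* **(C1)** Tori with $R\ge -1/i$ and $\operatorname{minA}\ge A_0>0$ VF-subconverge to a flat torus.
* **(C2)** (Gromov–Sormani.) A sequence with $R\ge0$ and $\operatorname{minA}\ge A_0>0$ has a VF-convergent subsequence. Further regularity of the limit is also conjectured.
* **(C3)** (Marques–Neves; see also [Sw].) Spheres with $R\ge 6-1/i$ and $\operatorname{minA}\ge4\pi-1/i$ VF-converge to the unit sphere.

### Previous results

Kazaras and Xu [KX1, Theorem 1.2] disproved (C1) with their *drawstring*, which pulls one closed geodesic to a point. In [KX2, §1.3] they pull a fixed closed oriented codimension-two submanifold, fully or partially, with a minA bound that may depend on the submanifold. These examples lose no volume, so they do not contradict the compactness assertion (C2). It is still stated as a conjecture in [MY2] and [Ru].

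More limits are known when no minA bound is required:

* tori collapsing to lower-dimensional spaces for $n\ge4$ [LNN];
* metrics conformal to the round $S^n$ for $n\geq4$ [LT];
* smaller conformal metrics in dimension 3, and quotients by compact connected submanifolds [KX2];
* limits made with tunnels, which contain small minimal surfaces [BDS, KS].

On the positive side, Mazurowski and Yao [MY1] proved that scalar curvature lower bounds pass from closed 3-manifolds $M_i$ to $N$ if the volumes converge and there are smooth $(1+o(1))$-Lipschitz surjections $M_i\to N$.

### New results

For a closed manifold $(M^n,g)$, let $\mathcal A(g)$ be the infimum of the masses of nonzero stationary $(n-1)$-varifolds having density at least 1 at every point of their support. It is finite by min-max theory, and the monotonicity formula gives
$$0<\mathcal A(g)\le\operatorname{minA}(g).$$
For the unit sphere, $\mathcal A=|S^{n-1}|$. Indeed, the cone over such a varifold is stationary, and its density at the vertex is at least 1 by upper semicontinuity.

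Call a map $\Phi:(M,d_g)\to X$ **admissible** if it is a 1-Lipschitz surjection onto a length space and its fibres are connected. Put $d_\Phi(p,q)=d_X(\Phi p,\Phi q)$.

**Theorem A.** *Let $(M^n,g)$ be closed, $n\ge3$, and let $\Phi:M\to X$ be admissible. There are smooth metrics $g_i$ on $M$ such that:*

1. *$R_{g_i}\ge R_g-1/i$;*
2. *$\operatorname{minA}(g_i)\ge\mathcal A(g_i)\ge\mathcal A(g)-1/i$;*
3. *$g_i\to g$ in $W^{1,n-1}$ and in $L^p$ for all $p<\infty$, so $\operatorname{vol}(g_i)\to\operatorname{vol}(g)$;*
4. *$d_{g_i}\to d_\Phi$ uniformly, so $(M,g_i)\to X$ in the Gromov–Hausdorff sense;*
5. *if $M$ is oriented, $(M,g_i)$ converges in the intrinsic flat sense to the integral current space defined by $\Phi_\#[M]$.*

*Conversely, if smooth metrics $g_i$ converge to $g$ in $L^1$ and $d_{g_i}$ converges uniformly, then the limit is $d_\Phi$ for some admissible $\Phi$.*

**Corollary 1.** *Let $n\geq 3$. Each space below is a Gromov–Hausdorff limit of $n$-tori with $R\ge-1/i$, $\operatorname{minA}\ge A_0>0$, bounded diameter, and volume bounded above and away from zero.*

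* *(a) $\mathbb T^n$ with an arbitrary Riemannian or reversible Finsler metric. The convergence is also intrinsic flat.*
* *(b) A flat torus with an arbitrary compact connected set $K$ pulled to a point. The convergence is VF exactly when $K$ has measure zero.*
* *(c) A point, or a flat torus of lower dimension. The intrinsic flat limit is zero.*

The main theorem of [KX1] is case (b) with $n=3$ and $K$ a closed geodesic. Taking $K$ to be the image of the boundary of a fundamental cube gives a VF limit homeomorphic to a sphere.

**Corollary 2.** *There are metrics $g_i$ on $S^3$ with*
$$R_{g_i}\ge6-\tfrac1i,\qquad \operatorname{minA}(g_i)\ge4\pi-\tfrac1i,\qquad \operatorname{vol}(g_i)\to2\pi^2,\qquad \operatorname{diam}(g_i)\to0 .$$
*One can instead arrange Gromov–Hausdorff convergence to $[0,\pi]$, or to the round sphere of radius $1/2$. In each case no subsequence VF-converges to any space. Thus (C2) and (C3) are false.*

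Corollary 1(a) cannot be upgraded to VF convergence in dimension 3.

**Theorem B.** *Let $(M_i,g_i)$ and $(N,h)$ be closed oriented Riemannian 3-manifolds with $M_i\to N$ in the VF sense. If $R_{g_i}\ge\kappa-o(1)$, then $R_h\ge\kappa$.*

So every Riemannian 3-torus is an intrinsic flat limit of a sequence as in (C1). By Theorem B and the torus rigidity theorem of Schoen–Yau and Gromov–Lawson, it is a VF limit of such a sequence if and only if it is flat. Unlike [MY1], Theorem B assumes no maps $M_i\to N$.

Our last result gives the scrunching of a region without minimal surfaces asked for in [So2]. The case of a round circle is in [KX2].

**Theorem C.** *For every compact connected $K\subset\mathbb R^3$ there are asymptotically flat metrics on $\mathbb R^3$ with $R>0$, ADM mass tending to zero, and no closed minimal surfaces, whose distance functions converge locally uniformly to that of Euclidean space with $K$ pulled to a point.*

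**Methods and credit.** The warped ansatz and $\log\log$ profile in §2 are adapted from [KX1, KX2]. Dense networks of strings appear in [LNN, LT, KX2]. The main new ingredient is the first-variation estimate of §3, which shows that limits of minimal hypersurfaces are stationary *across* the strings. This makes the area bound independent of the network. The network itself is chosen by a greedy procedure in §4. The proof of Theorem B follows the $\mu$-bubble comparison strategy of [MY1], with metric currents replacing maps.

## 2. An explicit drawstring along a geodesic segment

Put $m=n-1\ge2$. Take Fermi coordinates $(x,t)\in U=\{|x|<r_0\}\times I$ around an embedded geodesic arc. Here $x\in\mathbb R^m$, $r_0<1/10$, and the chart extends past $\overline U$. With $r=|x|$ and $g_0=|dx|^2+dt^2$,
$$g=g_0+q,\qquad |\partial^jq|\le Cr^{2-j}\quad(j=0,1,2).\tag{2.1}$$

Fix the following data:

* a function $0\le v\in C_c^\infty(I)$;
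* a cutoff $\chi=\chi_1(x)\chi_2(t)\in C_c^\infty(U;[0,1])$, with $\chi_1=1$ near $0$ and $\chi_2=1$ near $\operatorname{supp}v$;
* a smooth $\Theta:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

Constants $c,C>0$ may depend on all these data, but not on the parameter $\eta>0$, which is always taken sufficiently small. Define
$$\sigma=\exp(-e^{2/\eta}),\qquad s=\sqrt{r^2+\sigma^2},\qquad \ell=\log\log\frac1s,\qquad E=\frac1{s\log(1/s)},$$
$$u=v(t)\,\Theta(\eta\ell),\qquad \varphi=\eta^{3/2}\chi\ell,$$
and set
$$G=e^{2u/(m-1)}|dx|^2+e^{-2u}dt^2,\qquad \hat g=G+q,\qquad g_\eta=e^{2\varphi}\hat g .\tag{2.2}$$
Then $g_\eta$ is smooth and equals $g$ outside a compact subset of $U$.

We have $0<\eta\ell\le2$, with equality on the axis $\{x=0\}$. Hence $0\le\varphi\le2\eta^{1/2}$. Direct differentiation gives
$$|\partial\ell|\le E\le\frac1s,\qquad|\partial^2\ell|\le \frac{CE}s,\qquad
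-\Delta_x\ell=E^2\Big[\Big(m-\frac{2r^2}{s^2}\Big)\log\frac1s+\frac{r^2}{s^2}\Big]\ge E^2.\tag{2.3}$$
Consequently
$$|\partial\varphi|\le\eta^{3/2}\chi E+C\eta^{1/2},\qquad r|\partial\varphi|+r^2|\partial^2\varphi|\le C\eta^{1/2}.\tag{2.4}$$

Define the *core* $\Omega=\{\eta\ell\ge1,\ t\in\operatorname{supp}v\}$. Off $\Omega$ we have $\hat g=g$. On $\Omega$ we have $s\le\exp(-e^{1/\eta})$. Thus $\chi=1$ near $\Omega$, and on $\Omega$
$$E\ge\eta^{-2},\qquad |\partial u|\le C\eta E,\qquad|\partial^2u|\le Cs^{-2},\qquad|\partial_t^2u|\le C.\tag{2.5}$$
Since $u$ is bounded and $q$ is small on $\Omega$, the tensor $g_\eta$ is a metric, and $C^{-1}g\le g_\eta\le Cg$.

**Lemma 2.1.** *We have $R_{g_\eta}\ge R_g-C\eta^{1/2}$. As $\eta\to0$, $g_\eta\to g$ smoothly away from the axis, in $W^{1,m}$, and in every $L^p$ with $p<\infty$. On the axis, $|\partial_t|_{g_\eta}=e^{\varphi-v}$.*

*Proof.* We use the conformal change formula
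$$e^{2\varphi}R_{g_\eta}=R_{\hat g}-2m\Delta_{\hat g}\varphi-m(m-1)|d\varphi|_{\hat g}^2.\tag{2.6}$$

*Off the core.* Since $\partial_x\chi$ vanishes near the axis, (2.1), (2.3) and (2.4) give
$$\Delta_g\varphi\le-\eta^{3/2}\chi E^2+C\eta^{1/2},\qquad |d\varphi|^2\le C\eta^3\chi E^2+C\eta.$$
The curvature bound follows from (2.6).

*On the core.* We have $|\partial G|\le C/s$ and $|\partial^2G|\le C/s^2$. The coordinate formula for scalar curvature gives
$$|R_{\hat g}-R_G|\le C\big(|q|(|\partial^2G|+|\partial G|^2)+|\partial q||\partial G|+|\partial q|^2+|\partial^2q|\big)\le C.$$
A diagonal metric $\sum e^{2a_j}dy_j^2$ with bounded $a_j$ has scalar curvature
$$-2\sum_je^{-2a_j}\,\partial_j^2\Big(\sum_{k\ne j}a_k\Big)+O(|\partial a|^2).$$
For $G$, the inner sum vanishes whenever $y_j$ is an $x$-coordinate. Hence (2.5) gives $R_{\hat g}\ge-C\eta^2E^2$.

On the core, $\varphi=\eta^{3/2}\ell$ depends only on $x$, so
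$$\Delta_{\hat g}\varphi=\eta^{3/2}\big(e^{-2u/(m-1)}\Delta_x\ell+O(r^2E/s)+O(\eta E^2)\big)\le-c\eta^{3/2}E^2 .$$
Also $|d\varphi|^2\le C\eta^3E^2$. Thus $R_{g_\eta}\ge c\eta^{3/2}E^2\ge c\eta^{-5/2}$, which exceeds $R_g$.

*Convergence.* Smooth convergence away from the axis and the formula on the axis are immediate. Dominated convergence gives the $L^p$ statement. Finally,
$$|\partial(g_\eta-g)|\le C(\eta E+\eta^{1/2}),\qquad E\le \frac1{r\log(1/r)},$$
and the last function lies in $L^m(U)$ because $m\ge2$. ∎

From now on, $g_\eta$ denotes the result of performing this construction simultaneously in finitely many fixed, disjoint tubes. Let $L$ be the union of their closed axes.

## 3. Drawstrings create no small minimal hypersurfaces

For a metric $h$, a vector field $Y$ and a tangent hyperplane $P$, write $\operatorname{div}^h_PY=\frac12\operatorname{tr}^h_P(\mathcal L_Yh)$.

**Lemma 3.1.** *There are a smooth vector field $Z_\eta$ supported in the tubes, and a bounded Borel function $W_\eta\ge0$ on the bundle of hyperplanes, such that*
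$$\operatorname{div}_P^{g_\eta}Z_\eta\ge\tfrac12W_\eta-C,\tag{3.1}$$
*and, for every fixed smooth vector field $Y$,*
$$\big|\operatorname{div}_P^{g_\eta}Y-\operatorname{div}_P^{g}Y\big|\le C_Y\,\eta^{1/2}(W_\eta+1).\tag{3.2}$$
*The constants are independent of $\eta$.*

*Proof.* It suffices to work in one tube. Let $\nu$ be a $G$-unit normal of $P$, and let $\nu_t=G(\nu,e^u\partial_t)$ be its axial component. Define
$$W_\eta=\eta\chi E+\mathbf 1_\Omega\,\frac{\nu_t^2}s,\qquad Z_\eta=\chi Z_0,\qquad Z_0=f(s)\sum_j x_j\partial_{x_j},\qquad f=\frac{3-\eta\ell}s .$$

We first record how the metric enters the divergence. In coordinates,
$$\operatorname{div}_P^hY=\operatorname{tr}^h_P(\partial Y)+\tfrac12\operatorname{tr}^h_P(Y^k\partial_kh).$$
Here $\partial Y$ is the Jacobian matrix, and $\operatorname{tr}^h_P(\partial Y)=\sum_j h((\partial Y)e_j,e_j)$ for an $h$-orthonormal basis of $P$. For $h=G$, the second term equals
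$$Y(u)\Big[\frac{m-(1-\nu_t^2)}{m-1}-(1-\nu_t^2)\Big]=\frac m{m-1}Y(u)\,\nu_t^2 .$$
Adding $q$ to $G$ changes the divergence by $O(r^2|\partial Y|+r|Y|)$. The conformal factor adds exactly $mY(\varphi)$. Therefore
$$\operatorname{div}_P^{g_\eta}Y=\operatorname{tr}_P^G(\partial Y)+\frac m{m-1}Y(u)\nu_t^2+mY(\varphi)+O(r^2|\partial Y|+r|Y|).\tag{3.3}$$

*Proof of (3.2).* Off $\Omega$, the difference is exactly $mY(\varphi)$, and (2.4) applies. On $\Omega$, (3.3) bounds both divergences in absolute value by
$$C_Y(1+\eta E\nu_t^2+\eta^{3/2}E)\le C_Y\eta^{1/2}W_\eta,$$
where we used $\eta^{-2}\le E\le1/s$.

*Proof of (3.1).* We have $1/s\le f\le3/s$ and $(sf)'=\eta E$. In particular, $f'\le0$.

The matrix $\partial Z_0$ is $G$-self-adjoint and annihilates $\partial_t$. On the $x$-space its eigenvalues are $f$, with multiplicity $m-1$, and
$$\lambda=f+f'r^2/s\in[\eta E,f].$$
Hence
$$\operatorname{tr}^G_P(\partial Z_0)\ge(m-1)f+\lambda-f(1-\nu_t^2)\ge\eta E+\frac{\nu_t^2}s .$$
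Since $|Z_0|\le3$, this gives $\operatorname{tr}_P^G(\partial Z_\eta)\ge W_\eta-C$.

For $Y=Z_\eta$, the other terms of (3.3) are bounded in absolute value by
$$C\big(\mathbf 1_\Omega\,\eta E\nu_t^2+\eta^{3/2}\chi E+1\big)\le C\eta^{1/2}W_\eta+C.$$
This proves (3.1). ∎

**Proposition 3.2.** *If $M$ is closed, then $\liminf_{\eta\to0}\mathcal A(g_\eta)\ge\mathcal A(g)$.*

*Proof.* We regard varifolds as measures on the bundle of hyperplanes, which does not depend on the metric. Let $\eta_j\to0$, and let $V_j$ be a competitor for $\mathcal A(g_{\eta_j})$ of mass $a_j$, with $a_j\to a<\infty$. We must show that $a\ge\mathcal A(g)$. After passing to a subsequence, $V_j/a_j$ converges to a varifold $V$ of mass 1.

Stationarity and (3.1) give $\int W_{\eta_j}\,dV_j\le Ca_j$. Stationarity and (3.2) then give
$$\Big|\int\operatorname{div}^g_PY\,dV_j\Big|\le C_Y\eta_j^{1/2}a_j$$
for every smooth $Y$. Thus $V$ is $g$-stationary on all of $M$.

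The monotonicity formula [Al] gives $\|V\|(B_\rho)\le C\rho^m$ for all small balls. Since $m\ge2$ and $L$ is a finite union of arcs, $\|V\|(L)=0$. So $\operatorname{spt}\|V\|\setminus L$ is nonempty and dense in $\operatorname{spt}\|V\|$.

Take $p$ in this set, and choose $p_j\in\operatorname{spt}\|V_j\|$ with $p_j\to p$. The metrics converge smoothly near $p$, and $V_j$ has density at least 1 at $p_j$. Monotonicity gives
$$\|V_j\|\big(B^{g_{\eta_j}}_\rho(p_j)\big)\ge e^{-C\rho}\omega_m\rho^m\qquad(\rho\le\rho_0),$$
with $C$ and $\rho_0>0$ independent of $j$. In the limit,
$$a\,\|V\|(\overline B_\rho(p))\ge e^{-C\rho}\omega_m\rho^m.$$
Hence $a>0$, and $aV$ has density at least 1 at $p$. By upper semicontinuity of density, this holds on its entire support. Thus $aV$ is a competitor for $\mathcal A(g)$. ∎

## 4. Choosing the segments

Let $\mathcal S=\{S_1,\dots,S_k\}$ be a finite family of nonempty compact sets. Let $d_{\mathcal S}$ be the largest pseudometric that is at most $d_g$ and gives each $S_j$ diameter zero. Explicitly, $d_{\mathcal S}(p,q)$ is the minimum of $d_g(p,q)$ and the costs of the *chains*
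$$d_g(p,S_{j_1})+d_g(S_{j_1},S_{j_2})+\dots+d_g(S_{j_l},q)$$
with distinct indices. In particular,
$$\text{moving each $S_j$ by Hausdorff distance at most $\delta$ changes $d_{\mathcal S}$ by at most $2k\delta$.}\tag{4.1}$$

**Proposition 4.1.** *If $\Phi$ is admissible, then $d=d_\Phi$ is a uniform limit of pseudometrics $d_{\mathcal S}$, where each $\mathcal S$ is a finite family of pairwise disjoint embedded geodesic segments.*

*Proof.* We first treat one pair of points, allowing segments to intersect.

**Claim.** *Suppose $d_{\mathcal S}\ge d-\beta$ with $\beta\geq0$. Given $p,q\in M$ and a small $\delta>0$, one can add finitely many geodesic segments of length at most $\delta$ to obtain $\mathcal S'$ with*
$$d_{\mathcal S'}(p,q)\le d(p,q)+\delta,\qquad d_{\mathcal S'}\ge d-3\beta-7\delta\quad\text{on }M\times M .$$

Let $\gamma:[0,b]\to X$ be a unit-speed shortest path from $\Phi p$ to $\Phi q$. Open balls in $X$ are connected, and $\Phi$ is a closed surjection with connected fibres. So each $\Phi^{-1}(B_\delta(\gamma(\tau)))$ is open and connected.

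Subdivide $[0,b]$ with mesh less than $\delta$. Lift the subdivision points to $M$, and join consecutive lifts by broken geodesics inside these open sets. We obtain a broken geodesic $p=p_0,\dots,p_k=q$, with edges $I_j=[p_{j-1},p_j]$ of length at most $\delta$, and numbers $0=\tau_0\le\tau_1\le\dots\le\tau_k\le b$, such that $\Phi(I_j)\subset B_\delta(\gamma(\tau_j))$. For $z\in I_j$ and $z'\in I_{j'}$ it follows that
$$|d(p,z)-\tau_j|\le\delta,\qquad d(z,z')\le|\tau_j-\tau_{j'}|+2\delta.\tag{4.2}$$

Start from $\mathcal S_0=\mathcal S$, write $D_j=d_{\mathcal S_j}(p,\cdot)$, and define
$$\mathcal S_j=\begin{cases}\mathcal S_{j-1}\cup\{I_j\}&\text{if }D_{j-1}(p_{j-1})>\tau_j,\\ \mathcal S_{j-1}&\text{otherwise.}\end{cases}$$
We prove by induction that
$$D_j(p_j)\le\tau_j+\delta,\qquad D_j\ge d(p,\cdot)-\beta-2\delta\quad\text{on }M.\tag{4.3}$$
Both inequalities hold for $j=0$, and the inductive step is immediate if $I_j$ is not added.

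Suppose $I_j$ is added. Then $D_j(p_j)\le D_{j-1}(p_{j-1})\le\tau_j+\delta$. For the lower bound, consider an optimal chain from $p$ to a point $z$. If it does not use $I_j$, the inductive hypothesis applies. Otherwise:

* The part before $I_j$ costs at least $\min_{I_j}D_{j-1}\ge\tau_j-\delta$.
* Let $I_{j'}$ be the last member of $\mathcal S_j\setminus\mathcal S$ in the chain, so that $j'\le j$. The part after $I_{j'}$ starts at some $z'\in I_{j'}$ and uses only $\mathcal S$. It costs at least $d(z',z)-\beta\ge d(p,z)-\tau_j-\delta-\beta$.

Adding these two bounds proves (4.3).

Put $\mathcal S'=\mathcal S_k$. The first assertion of the Claim follows from (4.3). By (4.2) and (4.3),
$$\tau_j-\beta-3\delta\le D_k\le\tau_j+2\delta\quad\text{on }I_j.$$
So for $z\in I_j$ and $z'\in I_{j'}$,
$$d_{\mathcal S'}(z,z')\ge|D_k(z)-D_k(z')|\ge d(z,z')-\beta-7\delta .$$
Now take any chain that uses a new segment. Split it where it enters its first new segment and where it leaves its last. The middle part loses at most $\beta+7\delta$ relative to $d$, and each outer part loses at most $\beta$. This proves the Claim.

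Fix $\varepsilon>0$ and a finite $\varepsilon$-net of $(M,d_g)$. Start with $\mathcal S=\emptyset$ and $\beta=0$, and apply the Claim successively to all $J$ pairs of net points, with $4\cdot3^J\delta\le\varepsilon$. Since both $d$ and $d_{\mathcal S}$ are at most $d_g$, the final family satisfies
$$d-\varepsilon\le d_{\mathcal S}\le d+5\varepsilon.$$
As $n\ge3$, a generic small perturbation of the endpoints makes these short geodesic segments pairwise disjoint. By (4.1), this changes $d_{\mathcal S}$ arbitrarily little. ∎

**Lemma 4.2.** *Given a finite family $\mathcal S$ of disjoint embedded geodesic segments and $\varepsilon>0$, the data of §2 can be chosen so that $|d_{g_\eta}-d_{\mathcal S}|\le2\varepsilon$ for all small $\eta$. On a complete noncompact manifold, this holds on any prescribed compact set.*

*Proof.* Choose disjoint tubes $U_j\supset S_j$ lying within distance $\varepsilon/k$ of $S_j$. Choose $v=\Lambda$ on each $S_j$, where $e^{-\Lambda}\sum_j\operatorname{length}(S_j)\le\varepsilon$. Since $g_\eta=g$ outside the tubes, (4.1) gives
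$$d_{g_\eta}\ge d_{\{\overline U_1,\dots,\overline U_k\}}\ge d_{\mathcal S}-2\varepsilon .$$

Any two points are joined by an almost shortest $g$-path meeting $L$ at most at its endpoints. Dominated convergence therefore gives $\limsup_{\eta\to0}d_{g_\eta}\le d_g$ pointwise. The total $g_\eta$-length of the segments tends to a number at most $\varepsilon$. Following an optimal chain, we get $\limsup d_{g_\eta}\le d_{\mathcal S}+\varepsilon$ pointwise. This is uniform on compact sets, because $g_\eta\le Cg$ makes the distance functions equicontinuous. ∎

## 5. Proofs of Theorems A and C and the corollaries

**Proof of Theorem A.** For each $i$, Proposition 4.1 and Lemma 4.2 provide tubes and data with $|d_{g_\eta}-d_\Phi|\le1/i$ for all small $\eta$. Fix these data. By Lemma 2.1 and Proposition 3.2, we can take $\eta$ so small that $g_i=g_\eta$ also satisfies (1), (2), and
$$\|g_i-g\|_{W^{1,n-1}}+\|g_i-g\|_{L^i}\le1/i.$$
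This proves (1)–(4).

For (5), we use the standard linear homotopy in a Banach space (cf. [SW]). Map $M$ into $C(M)$ by
$$F_i(p)=d_{g_i}(p,\cdot),\qquad F(p)=d_\Phi(p,\cdot).$$
The map $F_i$ embeds $(M,d_{g_i})$ isometrically, and $F$ is $\Phi$ followed by an isometric embedding of $X$. Moreover, $\|F_i(p)-F(p)\|\le1/i$.

The homotopy $(p,\lambda)\mapsto(1-\lambda)F_i(p)+\lambda F(p)$ is therefore $\sqrt2$-Lipschitz for the metric $g+g_i+i^{-2}d\lambda^2$. It pushes $[M\times[0,1]]$ forward to an integral current with boundary $\pm(F_{i\#}[M]-F_\#[M])$ and mass at most
$$2^{(n+1)/2}\,i^{-1}\operatorname{vol}(M,g+g_i).$$
By (3), this tends to zero, proving (5).

For the converse, let $d=\lim d_{g_i}$. This is a continuous pseudometric. Its metric quotient $X$ is a compact Gromov–Hausdorff limit of length spaces, hence a length space.

If $d(p,q)=0$, then $g_i$-shortest paths from $p$ to $q$ subconverge in the Hausdorff topology of $M$. The limit is a connected set containing $p$ and $q$ on which $d$ vanishes. So the fibres are connected.

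Finally, foliate a small neighbourhood of a $g$-shortest path by nearby curves. By $L^1$ convergence and Fubini's theorem, along a subsequence the $g_i$-lengths of almost all these curves converge to their $g$-lengths. Continuity of $d$ gives $d\le d_g$. ∎

**Proof of Corollary 1.** Apply Theorem A with $g$ flat.

For (a), take $g$ large enough to dominate the given metric, and let $\Phi$ be the identity.

For (b), take $d_\Phi=d_{\{K\}}$. The map $\Phi$ is an injective local isometry off $K$ and sends $K$ to a point. Thus $\Phi_\#[\mathbb T^n]$ has mass $\operatorname{vol}(\mathbb T^n\setminus K)$.

For (c), let $\Phi$ be the projection of a product onto a factor. The pushforward current vanishes because $\mathcal H^n(X)=0$. ∎

**Proof of Corollary 2.** Take the unit sphere, for which $\mathcal A=4\pi$. Let $\Phi$ be a constant map, the distance from a pole, or the scaling by $1/2$. The intrinsic flat limits have masses $0$, $0$ and $2\pi^2/8$ respectively, whereas the volumes tend to $2\pi^2$. Since intrinsic flat limits are unique, no subsequence VF-converges. ∎

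**Proof of Theorem C.** For $0<a<1/4$, let
$$g=w^4|dy|^2,\qquad w=1+a(1+|y|^2)^{-1/2}.$$
Since $\Delta w<0$, we have $R_g>0$. The ADM mass is $2a$. The position field $Y=\sum y_j\partial_{y_j}$ satisfies
$$\operatorname{div}^g_PY=2+4Y(w)/w\ge1.$$

Since $K$ is compact and connected, there is a broken $g$-geodesic whose image $\Gamma$ is within Hausdorff distance $a$ of $K$. Its family of edges $\mathcal S$ satisfies $d_{\mathcal S}=d_{\{\Gamma\}}$. Perturb the edges to be disjoint, changing $d_{\mathcal S}$ by at most $a$. Then apply Lemma 4.2 with $\varepsilon=a$ on the set $\{|y|\le1/a\}$.

The modification has compact support. So the mass is unchanged, and $R_{g_\eta}>0$ for small $\eta$. By Lemma 3.1,
$$\operatorname{div}_P^{g_\eta}\big(Y+2C_Y\eta^{1/2}Z_\eta\big)\ge1-C\eta^{1/2}>0$$
for every tangent plane $P$. The first variation formula now excludes closed minimal surfaces. Let $a\to0$, choosing $\eta=\eta(a)$ sufficiently small. ∎

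## 6. Proof of Theorem B

By [SW, Theorem 4.2], we may embed all the $M_i$ and $N$, preserving distances, into one complete separable metric space $\mathcal Z$, so that $[M_i]\to[N]$ weakly as Ambrosio–Kirchheim currents. We write $\mathbf M$ for mass and use two facts.

**(M)** If $S_i\to S$ weakly, then the mass measures are lower semicontinuous on open sets [AK]. If also $\mathbf M(S_i)\to\mathbf M(S)$, then $\|S_i\|\to\|S\|$ against bounded continuous functions, by the portmanteau theorem. In particular, the volume measures of $M_i$ converge to that of $N$.

**(K)** Let $S_i$ be integral currents of a fixed dimension, supported in $M_i$, with $\mathbf M(S_i)+\mathbf M(\partial S_i)$ bounded. Suppose that $\|S_i\|\{d(\cdot,N)>\delta\}\to0$ for each $\delta>0$. Then a subsequence converges weakly to an integral current in $N$.

To prove (K), use slicing and a diagonal argument to find $\delta_i\to0$ such that the restrictions $S_i'$ of $S_i$ to $\{d(\cdot,N)\le\delta_i\}$ are integral, have bounded boundary mass, and satisfy $\mathbf M(S_i-S_i')\to0$. They are all supported in the compact set
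$$N\cup\bigcup_i\big(M_i\cap\{d(\cdot,N)\le\delta_i\}\big).$$
The compactness and closure theorems [AK, Theorems 5.2 and 8.5] then apply.

Suppose now, for a contradiction, that $R_h(o)<\kappa$ at some $o\in N$.

**Step 1: a model problem on $N$.** Let $\rho=d_{\mathcal Z}(o,\cdot)$. For small $r$, put $B=N\cap\{\rho<r\}$ and $\Sigma=\partial B$.

Choose a smooth vector field $Y$ on $N$ with $|Y|\le1$ and $Y=\nabla\rho$ near $\Sigma$. Choose a smooth function $\psi$ that is negative on $B$, positive outside $\overline B$, and equal to $(\rho-r)^3$ near $\Sigma$. Set $f=\operatorname{div}Y-\psi$. Every finite-perimeter set $A\subset N$ satisfies
$$J(A):=\operatorname{Per}(A)-\int_Af\ \ge\ \int_A\psi\ \ge\ \int_B\psi=J(B).$$
Thus $B$ is the unique minimizer of $J$, up to null sets.

Let $H=\Delta\rho$. Along $\Sigma$ we have $f=H$ and $\nabla f=\nabla H$. The standard expansions for small geodesic spheres give
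$$|\mathring{\mathrm{II}}|=O(r),\qquad|\nabla^\Sigma H|=O(1),\qquad\partial_\rho H=-2r^{-2}+O(1).$$
Hence $|\nabla f|=-\partial_\rho H+O(r^2)$ on $\Sigma$.

For any two-sided surface with mean curvature $H$ and Gauss curvature $K_\Sigma$, the Gauss equation gives
$$|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)=\tfrac12R+\tfrac34H^2+\tfrac12|\mathring{\mathrm{II}}|^2-K_\Sigma.\tag{6.1}$$
On our geodesic sphere, the left side equals $-\partial_\rho H$. By Gauss–Bonnet,
$$\int_\Sigma\Big(\frac\kappa2+\frac34f^2-|\nabla f|\Big)=4\pi+\int_\Sigma\Big(\frac{\kappa-R_h}2+O(r^2)\Big)>4\pi\tag{6.2}$$
for small $r$. Fix such an $r$.

**Step 2: transferring $f$ to $M_i$.** We extend $f$ while almost preserving its local Lipschitz constants (cf. [DGP]).

Fix $\varepsilon>0$. Cover $N$ by finitely many open balls $O_\alpha\subset\mathcal Z$, $\alpha\ge1$, centred on $N$. Take them so small that $f|_{O_\alpha\cap N}$ has Lipschitz constant
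$$\lambda_\alpha\le\inf_{O_\alpha\cap N}|\nabla f|+\varepsilon.$$
By McShane's theorem, this restriction extends to a bounded $\lambda_\alpha$-Lipschitz function $F_\alpha$ on $\mathcal Z$. Add $O_0=\mathcal Z\setminus N$, with $F_0=0$ and $\lambda_0=0$.

Take a Lipschitz partition of unity $\theta_\alpha$ with $\operatorname{supp}\theta_\alpha\subset O_\alpha$. Take bounded continuous functions $b_\alpha\ge0$ that vanish outside $O_\alpha$ and are at least $\operatorname{Lip}\theta_\alpha$ on $\operatorname{supp}\theta_\alpha$. Put
$$F=\sum\theta_\alpha F_\alpha,\qquad \omega=\sum\theta_\alpha\lambda_\alpha+\sum b_\alpha|F_\alpha-F|.$$
Both functions are bounded and continuous. On $N$ we have $F=f$ and $\omega\le|\nabla f|+\varepsilon$.

Almost everywhere on $M_i$,
$$\nabla F=\sum\theta_\alpha\nabla F_\alpha+\sum(F_\alpha-F)\nabla\theta_\alpha,$$
so $|\nabla F|\le\omega$. Mollifying on $M_i$ gives $f_i\in C^\infty(M_i)$ with
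$$\sup_{M_i}|f_i-F|\to0,\qquad|\nabla f_i|\le\omega+\varepsilon.\tag{6.3}$$

**Step 3: convergence of minimizers.** Let $A_i$ minimize
$$J_i(A)=\operatorname{Per}(A)-\int_Af_i$$
among all finite-perimeter subsets of $M_i$. Since $J_i(A_i)\le J_i(\emptyset)=0$, the perimeters are bounded. By standard regularity in dimension 3, $\partial A_i$ is a smooth closed embedded surface, possibly empty or disconnected, with mean curvature $f_i$.

The coarea formula and (M) give, for small $\delta>0$,
$$\limsup_i\int_{r-\delta}^{r+\delta}\operatorname{Per}(M_i\cap\{\rho<t\})\,dt\le\operatorname{vol}_h\{|\rho-r|\le\delta\}=2\delta|\Sigma|+o(\delta).$$
So there are $t_i\to r$ with $\limsup\operatorname{Per}(M_i\cap\{\rho<t_i\})\le|\Sigma|$. Using these sets as competitors,
$$\limsup J_i(A_i)\le J(B).\tag{6.4}$$

By (K), along a subsequence $[A_i]\to\vartheta[N]$ for an integer-valued $BV$ function $\vartheta$. Then $[M_i\setminus A_i]\to(1-\vartheta)[N]$. Lower semicontinuity and volume convergence give
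$$\int_N\big(|\vartheta|+|1-\vartheta|\big)\le\operatorname{vol}(N).$$
It follows that $\vartheta=\mathbf 1_A$ for some set $A$, and that $\operatorname{vol}(A_i)\to\operatorname{vol}(A)$.

By (M), $\int_{A_i}f_i\to\int_Af$ and $\operatorname{Per}(A)\le\liminf\operatorname{Per}(A_i)$. Now (6.4) and the uniqueness in Step 1 force $A=B$ and $|\partial A_i|\to|\Sigma|$. By (M) again, the area measures of $\partial A_i$ converge to that of $\Sigma$.

**Step 4: one component carries almost all the area.** Let $\Gamma_i$ be any union of components of $\partial A_i$. By (K), a subsequence of $[\Gamma_i]$ converges to an integral cycle $S$ in $N$, and
$$\mathbf M(S)+\mathbf M([\Sigma]-S)\le|\Sigma|.$$
The parts of these two masses lying on $\Sigma$ already sum to at least $|\Sigma|$. So $S$ is supported in $\Sigma$. By the constancy theorem, $S=k[\Sigma]$ with $k\in\mathbb Z$, and the inequality forces $k\in\{0,1\}$.

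Neither $\Gamma_i$ nor its complement in $\partial A_i$ can then lose mass in the limit. Thus every subsequential limit of $|\Gamma_i|$ is $0$ or $|\Sigma|$.

Let $\Sigma_i$ be a component of largest area. If $|\Sigma_i|\to0$ along a subsequence, we could form unions of components with area tending to $|\Sigma|/2$, which is impossible. Hence $|\Sigma_i|\to|\Sigma|$, and the area measures of $\Sigma_i$ converge to that of $\Sigma$.

**Step 5: stability.** The second variation of $J_i$, with unit normal speed on $\Sigma_i$ and zero speed on the other components, gives
$$\int_{\Sigma_i}\big(|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)+\partial_\nu f_i\big)\le0.$$
Since $\Sigma_i$ is connected, (6.1) and Gauss–Bonnet yield
$$\int_{\Sigma_i}\Big(\frac{R_{g_i}}2+\frac34f_i^2-|\nabla f_i|\Big)\le4\pi .$$
Use $R_{g_i}\ge\kappa-o(1)$, (6.3) and Step 4 to pass to the limit:
$$\int_\Sigma\Big(\frac\kappa2+\frac34f^2-|\nabla f|-2\varepsilon\Big)\le4\pi .$$
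For small $\varepsilon$, this contradicts (6.2). ∎
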